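# Interacting Fermions in a Trap: Global Statistics and Ground State Energy in Any Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Non-interacting fermions in a trap in $\mathbb R^d$ form a determinantal point process. For the harmonic trap it is the Hermitian limit of the $d$-dimensional elliptic Ginibre ensemble. We add a mean-field pair interaction of positive type and arbitrary strength, which destroys the determinantal structure, and determine the global statistics of the ground state in every dimension. Smooth linear statistics converge to a Gaussian field, whose covariance is given explicitly by the interaction and the classical flow on the Fermi surface. We also find the leading exchange and correlation corrections to the Hartree energy. Both formulas are those of the random phase approximation, whose rigorous derivations have so far required translation invariance. No assumption is made on the classical dynamics, on spectral gaps, or on the filling of shells. The main tool is a sharp comparison between the energy of the fermions and that of their collective modes.

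## I. Introduction

In their ground state, $N$ non-interacting fermions in a harmonic trap on the line are distributed like the eigenvalues of the Gaussian unitary ensemble (GUE). In $\mathbb R^d$ there is no matrix model, but the particles still form a determinantal point process, see the review [2]. Akemann, Duits and Molag [1] obtained this process as the Hermitian limit of an elliptic Ginibre ensemble on $\mathbb C^d$, and derived its local statistics from a contour integral for the kernel. On the global scale they proved the formula of Forrester and Jancovici [3], by which the long-range correlations of the planar ensemble are carried by the boundary of the droplet. This boundary term turns into the global fluctuations of the GUE, compare [4]. For general traps, local universality and central limit theorems are due to Deleporte and Lambert [5–7]. The entanglement entropy was recently found by Ma and Zheng [8].

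All these results rest on the correlation kernel, and there is no such kernel once the particles interact. The question is what then becomes of the fluctuations. We refer to [9] for predictions in one dimension. In general, physicists use the random phase approximation (RPA) [10–13], which treats the deformations of the Fermi surface as a system of harmonic oscillators.

For fermions on a three-dimensional torus in the mean-field regime, the RPA energy was established by Benedikter, Nam, Porta, Schlein and Seiringer [14] for weak interactions. It was then proved without a smallness condition in [15, 16], and for the Coulomb interaction in [17]. An upper bound in the thermodynamic limit appeared recently [18]. These works use translation invariance in an essential way. In a trap the law of large numbers is known and is given by Thomas–Fermi theory [19]. To our knowledge, neither the fluctuations of the ground state nor the correlation energy have been determined there.

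We settle both questions for bounded interactions of positive type. The rest of this section describes the model and the results. Section II contains the one-particle analysis, and Section III the construction of the collective modes, which is the core of the paper. The energy is computed in Section IV and the global statistics in Section V.

### A. Introduction of the model

Let $d\ge1$ and put
$$\hbar=N^{-1/d},\qquad M=N\hbar=N^{1-1/d}.$$
On the antisymmetric functions in $L^2(\mathbb R^{dN})$ we consider
$$H_N=\sum_{j=1}^N\big(-\hbar^2\Delta_j+V(x_j)\big)+\frac1N\sum_{i<j}w(x_i-x_j),\tag{1}$$
with lowest eigenvalue $E_N$. A normalized state $\Psi_N$ defines a point process with joint density $|\Psi_N|^2$. We assume:

**(A1)** $V\in C^2(\mathbb R^d)$ is real and $V(x)\to\infty$ as $|x|\to\infty$.

**(A2)** $w(x)=\int e^{iq\cdot x}\nu(dq)$, where $\nu$ is an even positive measure with $\int(1+|q|)\,\nu(dq)<\infty$.

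The limiting density $\rho$ is the probability density that minimizes the strictly convex Thomas–Fermi functional [19]. It is characterized by the equation
$$\rho=\frac{|B^d|}{(2\pi)^d}\max(-U,0)^{d/2},\qquad U=V+w*\rho-\mu,\tag{2}$$
where $B^d$ is the unit ball and $\mu$ is a constant. The droplet is $\{U\le0\}$, and we assume that its edge is regular:

**(A3)** $\nabla U\neq0$ on $\{U=0\}$. If $d=1$, the droplet is an interval.

Then $\rho\in W^{1,1}$. Since $w\in C^1_b$, it follows that $U\in C^2$.

The fluctuations are centered by means of the Hartree energy
$$E^{\rm H}_N=\min_{0\le\gamma\le1,\ \operatorname{Tr}\gamma=N}\Big\{\operatorname{Tr}(-\hbar^2\Delta+V)\gamma+\frac1{2N}\iint w(x-x')\rho_\gamma(x)\rho_\gamma(x')\,dx\,dx'\Big\},\tag{3}$$
where $\rho_\gamma(x)=\gamma(x,x)$. A minimizer $\gamma_N$ exists because $-\hbar^2\Delta+V$ has compact resolvent, and by convexity we may take it real. We study the linear statistics
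$$\mathcal X_N(f)=\frac1{\sqrt M}\Big(\sum_{j=1}^Nf(x_j)-\operatorname{Tr}f\gamma_N\Big).\tag{4}$$

The test functions are taken from the real Hilbert space $\mathcal H_w$ of all real functions
$$f(x)=\int e^{iq\cdot x}g(q)\,\nu(dq),\qquad \|f\|_w^2=\int|g|^2d\nu<\infty.\tag{5}$$
If $\nu$ has a density bounded below by a multiple of a negative power of $1+|q|$, then $\mathcal H_w$ contains every real Schwartz function. An example is $w(x)=(1+|x|)e^{-|x|}$, for which $\mathcal H_w$ is the Sobolev space $H^{(d+3)/2}$.

The functions with compactly supported $g$ are dense, so $\mathcal H_w$ has an orthonormal basis $f_1,f_2,\dots$ in $C_b^\infty$. If the dimension is finite, we continue the sequence by zeros. Parseval's identity gives
$$w(x-x')=\sum_kf_k(x)f_k(x').\tag{6}$$
In particular (3) is strictly convex in the numbers $\operatorname{Tr}f_k\gamma$, so (4) does not depend on the choice of minimizer.

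### B. Statement of main results

Let $p(x,\xi)=|\xi|^2+U(x)$. Its Hamiltonian flow $\varphi_t$ preserves the Fermi surface $\Sigma=\{p=0\}$ and the finite measure $d\mathcal L=(2\pi)^{-d}\delta(p)\,dx\,d\xi$. Let $A$ be the self-adjoint operator on $L^2(\Sigma,\mathcal L)$ with $e^{itA}a=a\circ\varphi_t$, that is,
$$iAa=2\xi\cdot\nabla_xa-\nabla U\cdot\nabla_\xi a .$$
We regard functions of $x$ as functions on $\Sigma$. For $y>0$ we define a positive operator $\chi_y$ on $\mathcal H_w$ by
$$\langle f,\chi_yg\rangle_w=\Big\langle f,\frac{A^2}{A^2+y^2}\,g\Big\rangle_{L^2(\Sigma)}.\tag{7}$$
It is of trace class, and by (6)
$$\frac1\pi\int_0^\infty\operatorname{Tr}\chi_y\,dy=\frac12\int\big\langle e^{iq\cdot x},|A|e^{iq\cdot x}\big\rangle\,\nu(dq)\le C\int|q|\,\nu(dq)<\infty.\tag{8}$$

#### 1. Global statistics

The limiting variance is
$$\sigma^2(f)=\frac1\pi\int_0^\infty\big\langle f,\chi_y(1+\chi_y)^{-1}f\big\rangle_w\,dy.\tag{9}$$

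**Theorem I.1.** *Assume (A1)–(A3) and let $f\in\mathcal H_w$. Let $\Psi_N$ be ground states of $H_N$, or any normalized states of energy $E_N+o(\hbar)$. Then, as $N\to\infty$,*
$$\mathcal X_N(f)\to\mathcal N(0,\sigma^2(f))\ \text{ in distribution},\qquad \mathbb E\,\mathcal X_N(f)\to0,\qquad\mathbb E\,\mathcal X_N(f)^2\to\sigma^2(f).$$
*More generally, if the energy is at most $E_N+\varepsilon\hbar+o(\hbar)$, then for all real $t$*
$$\limsup_{N\to\infty}\Big|\mathbb E\,e^{it\mathcal X_N(f)}-e^{-t^2\sigma^2(f)/2}\Big|\le2|t|\,\|f\|_w\sqrt\varepsilon.\tag{10}$$

Since $\mathcal X_N$ is linear, the convergence holds jointly for finitely many test functions.

To interpret (9), write its integrand as
$$\min_{g\in\mathcal H_w}\big\{\langle f-g,\chi_y(f-g)\rangle_w+\|g\|_w^2\big\}.$$
The gas thus screens the test function, separately at each frequency. The choice $g=0$ gives the unscreened variance $\frac12\langle f,|A|f\rangle$. For $d=1$, with $\eta$ the angle variable on the closed orbit $\Sigma$, it equals
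$$\frac1{16\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{(f(\eta)-f(\eta'))^2}{1-\cos(\eta-\eta')}\,d\eta\,d\eta'.$$
This is the variance of the GUE [20] and of free fermions on the line [6]. Its kernel is the Forrester–Jancovici kernel of [1, 3], with the Fermi surface in the role of the boundary of the ellipse. Formula (9) extends it to all dimensions and to interacting particles.

#### 2. The ground state energy

**Theorem I.2.** *Assume (A1)–(A3). Then, as $N\to\infty$,*
$$E_N=E_N^{\rm H}-\frac{w(0)}2+\hbar E_{\rm RPA}+o(\hbar),\qquad E_{\rm RPA}=\frac1{2\pi}\int_0^\infty\log\det(1+\chi_y)\,dy.\tag{11}$$

**Remark I.3.** On a torus without external potential, $\chi_y$ is diagonal in the plane waves. Formula (11) then becomes that of [14–16], except that the term linear in $w$ is counted there as exchange energy. Assumption (A2) is the analogue of the assumption in [15, 16]. In contrast to those works we obtain no rate of convergence, and in contrast to [17] we do not cover the Coulomb interaction.

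**Remark I.4.** Assumption (A3) holds for $V=|x|^2$ whenever $w$ is small in $C_b^1$, but it is not a smallness condition. Take any $w$ as in (A2), and any confining $U\in C^2$ that satisfies (A3) and for which $\rho$ in (2) has mass one. Then $U$ is the effective potential of the trap $V=U-w*\rho$. The flow may therefore be periodic, integrable or chaotic, and for $d\ge2$ the droplet may be disconnected. For $d=1$, (A3) is the familiar one-cut condition.

### C. Overview of the proofs

Both theorems start from an exact representation of $H_N$. The Euler–Lagrange equation of (3) reads
$$\mathbf 1(K<0)\le\gamma_N\le\mathbf 1(K\le0),\qquad K=\frac{h_N}\hbar,\quad h_N=-\hbar^2\Delta+U_N,\quad U_N=V+\frac{w*\rho_{\gamma_N}}N-\mu_N,\tag{12}$$
where $\mu_N$ is such that the $N$-th eigenvalue of $h_N$ is zero. Write $d\Gamma(B)=\sum_jB_j$ for a one-particle operator $B$. By (6), the interaction in (1) equals $\frac1{2N}\sum_kd\Gamma(f_k)^2-\frac12w(0)$. Expanding each square around $\operatorname{Tr}f_k\gamma_N$ gives
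$$H_N=E_N^{\rm H}-\frac{w(0)}2+\hbar\Big(\mathbb K+\frac12\sum_k\mathcal X_N(f_k)^2\Big),\qquad\mathbb K=d\Gamma(K)-\operatorname{Tr}K\gamma_N\ge0.\tag{13}$$

We decompose the linear statistics according to the amount by which they change $\mathbb K$. On states of bounded energy the pieces satisfy canonical commutation relations, asymptotically in operator norm. Such density operators go back to Tomonaga [21] and, in higher dimensions, to Haldane [22]. Filtering in frequency replaces the decomposition of the Fermi surface into patches, which is not preserved by the flow in a trap.

The main new step is Proposition III.4, which shows that $\mathbb K$ dominates the energy of any finite family of these modes with constant exactly one. The components of frequency close to zero are not controlled by $\mathbb K$ when the Fermi level is nearly degenerate. We therefore keep them, and obtain the lower bound by completing a square. A matching upper bound forces the squares to be small, and Stein's method turns this into the central limit theorem.

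Several ingredients are borrowed. Lemma III.2 is an argument of Buchholz [23]. The energy cutoff is modeled on the localization method for bosons in [24]. The particle–hole estimates of Section IV are standard in [14–16], and completing a square in bosonic variables is also the idea behind [17]. Sum rules were applied to eigenvalue counting by Harrell and Stubbe [25].

## II. Semiclassical analysis at the Fermi level

The potentials $U_N$ depend on $N$ and are controlled only in $C^1$, so we give direct proofs of what we need. For operators, $o(1)$ refers to the operator norm as $N\to\infty$. The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$.

We fix a real orthonormal basis $u_i$ of common eigenfunctions of $K$ and $\gamma_N$, with $Ku_i=\lambda_iu_i$ and $\lambda_1\le\lambda_2\le\cdots$. We put $\mathbf 1_L=\mathbf 1(|K|\le L)$.

### A. Symbols and the Thomas–Fermi limit

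Let $T(a)=(2\pi\hbar)^{-d}\int_{\mathbb R^{2d}}a(z)|z\rangle\langle z|\,dz$ be the quantization by coherent states. It preserves positivity, and
$$\|T(a)\|\le\|a\|_\infty,\qquad \|T(a)\|_1\le(2\pi\hbar)^{-d}\|a\|_{L^1}.$$
For $a,b\in C_c(\mathbb R^{2d})$ and $g\in C_b(\mathbb R^d)$ one has
$$T(a)T(b)=T(ab)+o(1),\qquad gT(a)=T(ga)+o(1),\qquad\hbar^d\operatorname{Tr}T(a)T(b)\to(2\pi)^{-d}\!\int ab.\tag{14}$$
For $a\in C_c^\infty$, let $\operatorname{Op}(a)$ be the Weyl quantization of $a$, multiplied on both sides by a function $\zeta\in C_c^\infty(\mathbb R^d)$ that equals one near the $x$-projection of $\operatorname{supp}a$. For smooth $g$,
$$\operatorname{Op}(a)=T(a)+o(1),\qquad\frac i\hbar[\operatorname{Op}(a),g]=T(\nabla_\xi a\cdot\nabla g)+o(1).\tag{15}$$
These are standard consequences of the semiclassical calculus [27], extended to continuous functions by uniform approximation.

We say that a bounded sequence of operators $B$ *has symbol* $b\in C_b(\mathbb R^{2d})$ if $BT(a)=T(ba)+o(1)$ for all $a\in C_c$. The symbol of a product is the product of the symbols.

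**Lemma II.1.** *We have $U_N-U\to0$ in $C_b^1$, and $h_N$ has at most $CN$ eigenvalues in $(-\infty,1]$. Moreover:*

*(i) $\theta(h_N)=T(\theta\circ p)+o(1)$ for $\theta\in C_0(\mathbb R)$.*

*(ii) If $B$ has symbol $b$ and $\mathbf 1(K<0)\le\gamma\le\mathbf 1(K\le0)$, then for every fixed $L$*
$$\limsup_{N\to\infty}\|B\mathbf 1_L\|\le\sup_\Sigma|b|,\qquad\frac1N\operatorname{Tr}B\gamma\to(2\pi)^{-d}\int_{p<0}b.$$

*(iii) $e^{itK}T(a)e^{-itK}=T(a\circ\varphi_t)+o(1)$ for $a\in C_c$ and fixed $t$.*

*Proof.* The mean field in (12) is bounded by $w(0)$. Weyl's law for $-\hbar^2\Delta+V$ therefore shows that $\mu_N$ is bounded, and gives the bound on the number of eigenvalues. It follows that $\operatorname{Tr}V\gamma_N\le CN$, so the densities $\rho_{\gamma_N}/N$ are tight. Pass to a subsequence along which they converge weakly to $\rho_*$ and $\mu_N\to\mu_*$. Put $U_*=V+w*\rho_*-\mu_*$ and $p_*=|\xi|^2+U_*$. By (A2) and dominated convergence, $U_N-U_*\to0$ in $C_b^1$. We first prove (i) and (ii) with $p_*$ in place of $p$.

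For $a\in C_c^\infty$ we have $(h_N-i)\operatorname{Op}(a)=T((p_*-i)a)+o(1)$. By density,
$$(h_N-i)^{-1}T(b)=T\big(b/(p_*-i)\big)+o(1),\qquad b\in C_c.$$
Take $b=\beta(x)\beta(\xi)$, where $0\le\beta\le1$ equals one on a large ball. Since $-\hbar^2\Delta+V\le h_N+C$, the upper limit of $\|(h_N-i)^{-1}(1-T(b))\|$ tends to zero as the ball grows. This proves (i) for $\theta(s)=(s-i)^{-1}$, and the Stone–Weierstrass theorem gives it in general.

If $\theta\in C_c$ equals one near zero, then $B\mathbf 1_L=T(b\,\theta\circ p_*)\mathbf 1_L+o(1)$. Shrinking the support of $\theta$ gives the first part of (ii).

For the second part, let $a\in C_c$ be nonnegative. By (i) and (14),
$$N^{-1}\operatorname{Tr}T(a)\theta(h_N)\to(2\pi)^{-d}\int a\,\theta\circ p_*.$$
The set $\{p_*=0\}$ has measure zero, so squeezing $\gamma$ between two functions of $h_N$ gives the claim for $B=T(a)$. The general case follows by writing $B\gamma=B\theta(h_N)\gamma$ with a suitable $\theta\in C_c$, since $\operatorname{Tr}\gamma\le CN$.

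Taking $B=g(x)$ and $\gamma=\gamma_N$ shows that $(\rho_*,\mu_*)$ solves (2). Hence $U_*=U$, and the whole sequence converges.

It remains to prove (iii), and we may take $a\in C_c^\infty$. For smooth $\tilde U$, Schur's test gives
$$\hbar^{-1}\|[U_N-\tilde U,\operatorname{Op}(a)]\|\le C_a\sup|\nabla(U_N-\tilde U)|,$$
with the supremum over a ball containing $\operatorname{supp}\zeta$. Approximating $U$ in $C^1$ and using the Weyl calculus for $-\hbar^2\Delta+\tilde U$, we get
$$i[K,\operatorname{Op}(a)]=T(\dot a)+o(1),\qquad\dot a=2\xi\cdot\nabla_xa-\nabla U\cdot\nabla_\xi a.$$
The function $(s,z)\mapsto a(\varphi_s(z))$ is $C^1$. Given $\eta>0$, mollification yields a smooth family $a_s\in C_c^\infty$ with $|a_s-a\circ\varphi_s|\le\eta$ and $|\partial_sa_s-\dot a_s|\le\eta$ for $|s|\le|t|$. Differentiating $e^{-isK}\operatorname{Op}(a_s)e^{isK}$ in $s$ shows that the error in (iii) has upper limit at most $(2+|t|)\eta$. ∎

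By (iii), for $f\in C_b$ the operator $f(t)=e^{itK}fe^{-itK}$ has symbol $f\circ\varphi_t$.

### B. The number of levels near the Fermi energy

For real $g\in C_b^\infty$ write $g_{ij}=\langle u_i,gu_j\rangle$. Integration by parts gives
$$\sum_j(\lambda_j-\lambda_i)g_{ij}^2=\langle gu_i,(K-\lambda_i)gu_i\rangle=\hbar\|(\nabla g)u_i\|^2.\tag{16}$$
When we sum over $i\le n$, the terms with $j\le n$ cancel. Thus
$$\sum_{i\le n<j}(\lambda_j-\lambda_i)g_{ij}^2\le n\hbar\|\nabla g\|_\infty^2.\tag{17}$$

**Lemma II.2.** *For large $N$ and $1\le L\le1/\hbar$ we have $\operatorname{rank}\mathbf 1_L\le CLM$. Consequently $\#\{i\le N:\lambda_i\ge-L\}\le CLM$ for all $L\ge1$.*

*Proof.* Choose real $g^1,\dots,g^d\in C_c^\infty$ that agree with the coordinate functions on the droplet. The operator
$$B=\int_0^1\sum_l(g^l(t)-g^l)^2\,dt$$
has symbol $b=\int_0^1\sum_l(g^l\circ\varphi_t-g^l)^2dt$. By (A3) no trajectory in $\Sigma$ has constant position. Hence $b\ge2c>0$ on $\{|p|\le2\delta\}$ for some $\delta\in(0,1)$.

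Let $\theta$ be real, continuous, supported in $[-2\delta,2\delta]$ and equal to one on $[-\delta,\delta]$. By Lemma II.1(i) and the positivity of $T$,
$$\theta(h_N)B\theta(h_N)\ge2c\,\theta(h_N)^2-o(1).$$
So $\langle u_i,Bu_i\rangle\ge c$ whenever $|\lambda_i|\le\delta/\hbar$ and $N$ is large.

For such $i$ consider the measure $m_i=\sum_{l,j}(g^l_{ij})^2\delta_{\lambda_j-\lambda_i}$, whose mass is uniformly bounded. We have
$$c\le\int_0^1\!\!\int|e^{it\omega}-1|^2\,dm_i(\omega)\,dt\le\int|\omega|\,dm_i.$$
By (16), $\int\omega\,dm_i\ge0$, and therefore $\int_{\omega>0}\omega\,dm_i\ge c/2$. It follows that $\int_{\omega>\delta'}\omega\,dm_i\ge c/4$ for some fixed $\delta'>0$.

Let $[E-\delta',E]\subset[-\delta/\hbar,\delta/\hbar]$. Sum (17) over $g=g^l$, with $n\le CN$ the number of eigenvalues not exceeding $E$. Each eigenvalue in $[E-\delta',E]$ contributes at least $c/4$ to the left side, while the right side is at most $CM$. Covering $[-L,L]$ by such intervals proves the claim for $L\le\delta/\hbar$. For larger $L$ it follows from the bound $CN=CM/\hbar$. ∎

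### C. The choice of the Fermi sea

The minimizer $\gamma_N$ may have fractional eigenvalues on $\ker K$. We replace it by a projection.

By (6) and Dini's theorem, the bounded continuous functions $\tau_m=\sum_{k>m}f_k^2$ tend to zero uniformly on the droplet. Lemma II.1(ii) gives, for every $L$,
$$\lim_{m\to\infty}\limsup_{N\to\infty}\|\tau_m\mathbf 1_L\|=0.\tag{18}$$

**Lemma II.3.** *The $u_i\in\ker K$ can be ordered so that the projection $\Pi$ onto $u_1,\dots,u_N$ satisfies*
$$\sum_k|\operatorname{Tr}(\Pi-\gamma_N)f_k|^2=o(M).$$

*Proof.* For $d=1$ the eigenvalues are simple. Since $\operatorname{Tr}\gamma_N$ is an integer, $\gamma_N=\Pi$.

Let $d\ge2$, so that $M\to\infty$. To each of the at most $CM$ functions $u_i\in\ker K$ attach the vector $\mathbf x_i=(\langle u_i,f_ku_i\rangle)_k\in\ell^2$. It satisfies $|\mathbf x_i|^2\le w(0)$. Fix $\eta>0$. By (18), for large $N$ these vectors can be divided into $n_\eta$ classes of diameter at most $\eta$, with $n_\eta$ independent of $N$.

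We round the eigenvalues $\gamma_i$ of $\gamma_N$ step by step, and denote by $\mathbf r$ the accumulated change of $\sum\gamma_i\mathbf x_i$. Pick two fractional values $\gamma_i,\gamma_j$, from the same class if possible, and replace them by $\gamma_i+s$ and $\gamma_j-s$. Choose the sign of $s$ so that $s\,\mathbf r\cdot(\mathbf x_i-\mathbf x_j)\le0$, and increase $|s|$ until one of the two values reaches $0$ or $1$. This increases $|\mathbf r|^2$ by at most $|\mathbf x_i-\mathbf x_j|^2$.

Since the trace is an integer, we reach a projection after at most $CM$ steps. At most $n_\eta$ steps involve different classes. Thus
$$|\mathbf r|^2\le C\eta^2M+4w(0)n_\eta.$$
Let $\eta\to0$ sufficiently slowly with $N$. ∎

### D. The large $N$ behavior of commutators

For real $f\in C_b^\infty$ and $\theta\in C_c^\infty(\mathbb R)$, written as $\theta(\omega)=\int e^{it\omega}\hat\theta(t)\,dt$, define
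$$f^\theta=\int\hat\theta(t)f(t)\,dt,\qquad\text{so that}\quad(f^\theta)_{ij}=\theta(\lambda_i-\lambda_j)f_{ij}.$$
Let $\mathcal B$ be the complex span of these sequences of operators. It is closed under taking adjoints. The *frequencies* of $B\in\mathcal B$ are the points in the supports of the functions $\theta$ that occur in it.

By dominated convergence, $f^\theta$ has the symbol $\int\hat\theta(t)f\circ\varphi_t\,dt$, whose restriction to $\Sigma$ is $\theta(A)f$.

**Proposition II.4.** *Let $B\in\mathcal B$, and let $B'$ belong to $\mathcal B$ or be a real function in $C_b^\infty$. If $b$ and $b'$ are their symbols, then*
$$M^{-1}\operatorname{Tr}\Pi[B^*,B']\to\langle b,Ab'\rangle_{L^2(\Sigma)}.$$

*Proof.* We have $\operatorname{Tr}\Pi[(f^{\theta_1})^*,g^\theta]=\operatorname{Tr}\Pi[(f^{\theta_1\bar\theta})^*,g]$, so it suffices to treat $B'=g$. For every bounded operator $D$,
$$\operatorname{Tr}\Pi[D^*,g]=\sum_{i\le N}\big(\langle Du_i,\Pi^\perp gu_i\rangle-\langle\Pi^\perp gu_i,D^*u_i\rangle\big).\tag{19}$$
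For $D=B$, only indices with $\lambda_i$ in a fixed bounded interval contribute. If $g$ vanishes near the droplet, the sum is then $o(M)$ by Lemmas II.1(ii) and II.2. We may therefore assume $g\in C_c^\infty$.

The double commutator $[K,[K,g]]$ is a combination of the operators $(\hbar\nabla)^\beta$ with $|\beta|\le2$. Its coefficients are uniformly bounded and supported in $\operatorname{supp}g$, since only first derivatives of $U_N$ occur. The local elliptic estimate gives $\|(K-\lambda_i)^2gu_i\|\le C$ for $i\le N$. Hence
$$\|\Pi^\perp gu_i\|\le C(1+|\lambda_i|)^{-2}.$$
By Lemma II.2, the sum of these norms over $i\le N$ is at most $CM$, compare [26]. The part of the sum with $\lambda_i<-L$ is at most $CM/L$.

Now take $D=B-\operatorname{Op}(a)$ with $a\in C_c^\infty$. In (19), apply Lemma II.1(ii) to $D$ and $D^*$ for the indices with $\lambda_i\ge-L$. Letting $N\to\infty$ and then $L\to\infty$, we find
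$$\limsup_{N\to\infty}M^{-1}|\operatorname{Tr}\Pi[D^*,g]|\le C\sup_\Sigma|b-a|.$$
On the other hand, (15), Lemma II.1(ii) and the divergence theorem in $\xi$ give
$$\frac1M\operatorname{Tr}\Pi[\operatorname{Op}(a)^*,g]\to\frac{-i}{(2\pi)^d}\int_{p<0}\nabla_\xi\bar a\cdot\nabla g=-i\int_\Sigma\bar a\;2\xi\cdot\nabla g\,d\mathcal L=\langle a,Ag\rangle.$$
It remains to let $a\to b$ uniformly on $\Sigma$. ∎

## III. The collective modes

On the $N$-particle space we define
$$\Phi(B)=M^{-1/2}\big(d\Gamma(B)-\operatorname{Tr}\Pi B\big),\qquad\Phi_k=\Phi(f_k),\qquad\mathbb H=\mathbb K+\frac12\sum_k\Phi_k^2.$$
By Lemma II.3, the differences $\mathcal X_N(f_k)-\Phi_k$ are constants whose $\ell^2$ norm tends to zero. So the expectations of $\mathbb H$ and of the bracket in (13) differ by $o(1)$ whenever one of them is bounded. It is therefore enough to study $\mathbb H$.

Let $\mathsf a_i$ be the annihilation operator of $u_i$, and let $n_i=\mathsf a_i^*\mathsf a_i$. Then
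$$\mathbb K=\sum_{i>N}\lambda_in_i+\sum_{i\le N}|\lambda_i|(1-n_i),$$
and all terms are nonnegative. For $B\in\mathcal B$, the operator $\Phi(B)$ changes the eigenvalue of $\mathbb K$ by a frequency of $B$. We put $\mathbb P_E=\mathbf 1(\mathbb K\le E)$, and write $X\simeq Y$ if $\|(X-Y)\mathbb P_E\|\to0$ for every fixed $E$.

### A. Three preliminary lemmas

**Lemma III.1.** *For $B,B'$ as in Proposition II.4 and every $E$,*
$$\big\|\mathbb P_E\big([\Phi(B)^*,\Phi(B')]-\langle b,Ab'\rangle\big)\mathbb P_E\big\|\to0.$$
*If $B'\in\mathcal B$, then $[\Phi(B)^*,\Phi(B')]\simeq\langle b,Ab'\rangle$.*

*Proof.* In the range of $\mathbb P_E$, all levels below $-E$ are occupied and all levels above $E$ are empty. For a one-particle operator $D$, this gives $\mathbb P_E\Phi(D)\mathbb P_E=\mathbb P_E\Phi(\mathbf 1_ED\mathbf 1_E)\mathbb P_E$. For fermions $\|d\Gamma(\cdot)\|\le\|\cdot\|_1$, so Lemma II.2 yields
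$$\|\mathbb P_E\Phi(D)\mathbb P_E\|\le C_E\sqrt M\,\|D\mathbf 1_E\|.\tag{20}$$
Take $D=[B^*,B']$, which has symbol zero. Then
$$[\Phi(B)^*,\Phi(B')]=M^{-1}\operatorname{Tr}\Pi D+M^{-1/2}\Phi(D).$$
The first claim follows from Proposition II.4, (20) and Lemma II.1(ii). If $B'\in\mathcal B$, the commutator changes $\mathbb K$ by a bounded amount, which gives the second claim. ∎

**Lemma III.2.** *If all frequencies of $B\in\mathcal B$ are at least $\omega>0$, then*
$$\limsup_{N\to\infty}\big(\|\Phi(B)^*\mathbb P_E\|+\|\Phi(B)\mathbb P_E\|\big)\le C_B\sqrt{1+E}.$$

*Proof.* The operator $c=\Phi(B)^*$ lowers $\mathbb K$ by at least $\omega$. Thus $c\,\mathbb P_E=\mathbb P_{E-\omega}\,c\,\mathbb P_E$, and this vanishes for $E<\omega$. Taking adjoints and using Lemma III.1, we get
$$\|c\,\mathbb P_E\|^2\le\|c^*\mathbb P_{E-\omega}\|^2\le\|c\,\mathbb P_{E-\omega}\|^2+\langle b,Ab\rangle+o(1).$$
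Iteration proves both bounds. ∎

Fix $\vartheta\in C_c^\infty((-3,3))$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $[-2,2]$. Put $\vartheta_E=\vartheta(\mathbb K/E)$.

**Lemma III.3.** *For real $f\in C_b^\infty$, real $s$ and $E\ge1$,*
$$e^{-is\Phi(f)}\,\mathbb K\,e^{is\Phi(f)}\le2\mathbb K+C_fs^2,\qquad\|[\Phi(f),\vartheta_E]\|\le C_fE^{-1/2}.$$

*Proof.* With $J=i[\mathbb K,\Phi(f)]$ we have, as quadratic forms,
$$0\le e^{-is\Phi(f)}\,\mathbb K\,e^{is\Phi(f)}=\mathbb K+sJ+\frac{s^2}N\sum_j|\nabla f(x_j)|^2.$$
Hence $\pm sJ\le\mathbb K+Cs^2$, which gives the first bound.

Now take $s=\sqrt E$ and $\mathbb G=(1+\mathbb K/E)^{-1}$. Then $\pm J\le C\sqrt E\,\mathbb G^{-1}$, so
$$\|[\Phi(f),\mathbb G]\|=E^{-1}\|\mathbb GJ\mathbb G\|\le CE^{-1/2}.$$
The operator $\vartheta_E$ is a fixed $C_c^\infty$ function of $\mathbb G$. The second bound follows from its Fourier representation and the inequality $\|[\Phi(f),e^{it\mathbb G}]\|\le|t|\,\|[\Phi(f),\mathbb G]\|$. ∎

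### B. Construction of the modes

Let $A_+=\max(A,0)$ and
$$v_k=A_+^{1/2}f_k\in L^2(\Sigma),\qquad r_y(\omega)=\frac{2\omega}{\omega^2+y^2}.$$
Complex conjugation and the reflection $\xi\mapsto-\xi$ both fix the $f_k$ and anticommute with $A$. So for real $\theta$, the number $\langle f_k,\theta(A)f_l\rangle$ is real and equal to $\langle f_k,\theta(-A)f_l\rangle$. With (7) and (8), this gives
$$\langle f_k,\chi_yf_l\rangle_w=\langle v_k,r_y(A)v_l\rangle,\qquad\sum_k\|v_k\|^2=\frac1\pi\int_0^\infty\operatorname{Tr}\chi_y\,dy<\infty.\tag{21}$$

Fix an integer $m\ge1$. Choose finitely many points $0<t_0<t_1<\cdots$ with spacing at most $1/m$, and real functions $\theta_j\in C_c^\infty((t_{j-1},t_j))$, such that
$$\sum_{k\le m}\Big\|v_k-\sum_j\theta_j(A)v_k\Big\|^2\le\frac1m.\tag{22}$$
This is possible because the $t_j$ can be chosen to avoid the countably many eigenvalues of $A$.

For each $j$ take an orthonormal basis of the real span of the vectors $\theta_j(A)v_k$, $k\le m$. Together these bases form an orthonormal system $e_1,\dots,e_n$. If $e_\alpha$ belongs to the $j$-th interval, put $\omega_\alpha=t_{j-1}$. Then $e_\alpha=A_+^{1/2}b_\alpha$, where $b_\alpha$ is the symbol of a real linear combination $B_\alpha$ of the operators $f_k^{\theta_j}$. We define
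$$c_\alpha=\Phi(B_\alpha)^*,\qquad v_{\alpha k}=\langle e_\alpha,v_k\rangle\in\mathbb R.$$
By Lemma III.1,
$$[c_\alpha,c_\beta^*]\simeq\delta_{\alpha\beta},\qquad[c_\alpha,c_\beta]\simeq0,\qquad\mathbb P_E\big([c_\alpha,\Phi_k]-v_{\alpha k}\big)\mathbb P_E=o(1).\tag{23}$$
The second relation holds because $b_\alpha$ and $\bar b_\beta$ have spectral supports of opposite sign.

Each $c_\alpha$ and $c_\alpha^*$ changes $\mathbb K$ by a bounded amount. By Lemma III.2 it is also bounded on the range of each $\mathbb P_E$, uniformly in $N$. Relations $\simeq$ may therefore be multiplied on either side by polynomials in these operators.

### C. Comparison of the fermionic and bosonic energies

**Proposition III.4.** *Let $\mathbb B=\sum_\alpha\omega_\alpha c_\alpha^*c_\alpha$. For fixed $E$, and uniformly over unit vectors $\psi$ in the range of $\mathbb P_E$,*
$$\langle\psi,\mathbb B\psi\rangle\le\langle\psi,\mathbb K\psi\rangle+o(1).$$

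*Proof.* We compare the spectral projections of the two operators. For $s\ge0$ let
$$q_s(z)=\prod_{\mathbf n\in\mathbb N_0^n,\ \mathbf n\cdot\omega\le s}(z-\mathbf n\cdot\omega).$$
Expand the polynomial $\mathbf x\mapsto q_s(\mathbf x\cdot\omega)$ in the falling factorials $\prod_\alpha x_\alpha(x_\alpha-1)\cdots(x_\alpha-n_\alpha+1)$. By Newton's formula, the coefficient $\kappa_{\mathbf n}$ is a linear combination of the values at the integer points $0\le\mathbf x\le\mathbf n$. It therefore vanishes when $\mathbf n\cdot\omega\le s$.

Under the canonical commutation relations, the falling factorials of the $c_\alpha^*c_\alpha$ are the normally ordered products. So (23) gives the finite sum
$$q_s(\mathbb B)\simeq\sum_{\mathbf n\cdot\omega>s}\kappa_{\mathbf n}\,(c^*)^{\mathbf n}c^{\mathbf n}.$$
The operator $c^{\mathbf n}$ lowers $\mathbb K$ by at least $\mathbf n\cdot\omega$, and $\mathbb K\ge0$. The right side thus annihilates the range of $\mathbb P_s$, and $\|q_s(\mathbb B)\mathbb P_s\|\to0$.

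For $\eta>0$, the polynomial $q_s(z)$ is bounded below by a positive multiple of $1+z$ on $z>s+\eta$. Hence
$$\big\|(1+\mathbb B)\mathbf 1(\mathbb B>s+\eta)\,\mathbb P_s\big\|\to0.$$
Use this first with $s=E$, and then for $0\le s\le E$ together with dominated convergence. We obtain
$$\langle\psi,\mathbb B\psi\rangle\le\eta+\int_0^E\|\mathbf 1(\mathbb B>s+\eta)\psi\|^2ds+o(1)\le\eta+\int_0^E\|(1-\mathbb P_s)\psi\|^2ds+o(1).$$
The last integral equals $\langle\psi,\mathbb K\psi\rangle$, and $\eta$ is arbitrary. ∎

### D. Completing the square

Let $\Lambda=\operatorname{diag}(\omega_\alpha)$, and let $G$ be the real $n\times m$ matrix with entries $\sqrt{2\omega_\alpha}\,v_{\alpha k}$. Put
$$\Theta=(\Lambda^2+GG^T)^{1/2},\qquad\chi_y^{(m)}=G^T(\Lambda^2+y^2)^{-1}G\quad(y\ge0).$$
We have the matrix identities
$$\frac{\det(\Theta^2+y^2)}{\det(\Lambda^2+y^2)}=\det(1+\chi^{(m)}_y),\qquad G^T(\Theta^2+y^2)^{-1}G=\chi_y^{(m)}(1+\chi^{(m)}_y)^{-1}.\tag{24}$$
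Integrating over $y$ gives
$$\mathcal E_m:=\tfrac12\operatorname{Tr}(\Theta-\Lambda)=\frac1{2\pi}\int_0^\infty\log\det(1+\chi_y^{(m)})\,dy,\tag{25}$$
$$\sigma_m^2:=\tfrac12(G^T\Theta^{-1}G)_{11}=\frac1\pi\int_0^\infty\big(\chi_y^{(m)}(1+\chi_y^{(m)})^{-1}\big)_{11}\,dy.$$

**Lemma III.5.** *As $m\to\infty$, $\mathcal E_m\to E_{\rm RPA}$ and $\sigma_m^2\to\sigma^2(f_1)$. The same holds if each $\omega_\alpha$ is replaced by $\omega_\alpha+1/m$ and all columns $k\ge1$ are kept in $G$.*

*Proof.* Let $\mathsf v:\ell^2\to L^2(\Sigma)$ have the columns $v_k$. Let $\mathsf v_m$ have the columns $\sum_\alpha v_{\alpha k}e_\alpha$ for those $k$ that are kept, and zero otherwise. By (21) and (22), $\mathsf v_m\to\mathsf v$ in the Hilbert–Schmidt norm.

For fixed $y>0$ the function $r_y$ is bounded and Lipschitz. So the compression of $r_y(A)$ to the span of the $e_\alpha$ differs from $r_y(\Lambda)$ by $O(1/m)$. Therefore $\chi_y^{(m)}=\mathsf v_m^*r_y(\Lambda)\mathsf v_m$ tends to $\chi_y$ in trace norm. Furthermore,
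$$\int_0^\infty\operatorname{Tr}\chi_y^{(m)}\,dy=\pi\|\mathsf v_m\|_2^2\to\int_0^\infty\operatorname{Tr}\chi_y\,dy.$$
The integrands of $\mathcal E_m$ and $\sigma_m^2$ lie between $0$ and $\operatorname{Tr}\chi_y^{(m)}$, so the generalized dominated convergence theorem applies. ∎

Introduce the self-adjoint operators
$$Q_\alpha=\frac{c_\alpha+c_\alpha^*}{\sqrt{2\omega_\alpha}},\qquad P_\alpha=-i\sqrt{\frac{\omega_\alpha}2}\,(c_\alpha-c_\alpha^*),\qquad R=\Phi-G^TQ,$$
where $\Phi=(\Phi_1,\dots,\Phi_m)^T$. The remainder $R$ contains the components of frequency near zero. By (23), between two projections $\mathbb P_E$ we have
$$[Q_\alpha,P_\beta]\to i\delta_{\alpha\beta},\qquad [R_k,P_\alpha]\to0,\qquad[Q_\alpha,\Phi_k]\to0,\qquad i[P_\alpha,\Phi_k]\to G_{\alpha k}.\tag{26}$$
Set
$$\tilde Q=Q+\Theta^{-2}GR,\qquad D=\Theta\tilde Q+iP,\qquad W=(1+\chi_0^{(m)})^{-1/2}R,$$
$$\mathcal D(\psi)=\sum_\alpha\|D_\alpha\psi\|^2+\sum_{k\le m}\|W_k\psi\|^2.$$
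By (24) with $y=0$,
$$\Phi=G^T\tilde Q+(1+\chi_0^{(m)})^{-1/2}W.\tag{27}$$

**Proposition III.6.** *Let $\Psi_N$ be unit vectors with $\langle\Psi_N,\mathbb H\Psi_N\rangle$ bounded. For large fixed $E$, put $\psi=\vartheta_E\Psi_N/\|\vartheta_E\Psi_N\|$. Then $\|\psi-\Psi_N\|\le CE^{-1/2}$ and*
$$\langle\Psi_N,\mathbb H\Psi_N\rangle\ge\mathcal E_m+\tfrac12\mathcal D(\psi)+\tfrac12\big(\|\Phi_1\Psi_N\|^2-\|\Phi_1\psi\|^2\big)_+-C_mE^{-1/2}-o(1).$$

*Proof.* The first claim follows from Markov's inequality for $\mathbb K$. By Lemma III.3, passing from $\Psi_N$ to $\psi$ increases the expectation of $\mathbb K$, and of each $\Phi_k^2$ with $k\le m$, by at most $C_mE^{-1/2}$. The terms with $k>m$ are nonnegative and may be dropped. By Proposition III.4, it therefore suffices to show that
$$\langle\psi,\mathbb B\psi\rangle+\tfrac12\|\Phi\psi\|^2=\mathcal E_m+\tfrac12\mathcal D(\psi)+o(1).$$
Here and below, squared norms are summed over the components of a vector of operators. By (23) and (26),
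$$2\langle\psi,\mathbb B\psi\rangle=\|P\psi\|^2+\|\Lambda Q\psi\|^2-\operatorname{Tr}\Lambda+o(1),$$
$$\|D\psi\|^2=\|P\psi\|^2+\|\Theta\tilde Q\psi\|^2-\operatorname{Tr}\Theta+o(1).$$
Finally,
$$\|\Lambda Q\psi\|^2+\|(G^TQ+R)\psi\|^2=\|\Theta\tilde Q\psi\|^2+\|W\psi\|^2.$$
This is an identity between real quadratic forms in $(Q,R)$, so it needs no commutation relations. It follows from $1-G^T\Theta^{-2}G=(1+\chi_0^{(m)})^{-1}$. Combining the three formulas gives the claim. ∎

## IV. The ground state energy

For the upper bound we use polynomials in the fields $\Phi(B)$, applied to the Slater determinant $\Omega=u_1\wedge\dots\wedge u_N$.

### A. The fields in the Fermi sea

Define real measures on $[0,\infty)$ by
$$S^N_{f,g}=\frac1M\sum_{i\le N<j}f_{ij}\,g_{ij}\,\delta_{\lambda_j-\lambda_i},\qquad S^N_{kl}=S^N_{f_k,f_l}.$$
They determine the two-point functions:
$$\langle\Omega,\Phi(f_k^\theta)\Phi(f_l^{\theta'})\Omega\rangle=\int\theta(-\omega)\theta'(\omega)\,dS^N_{kl}(\omega).\tag{28}$$
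For $L\ge1$, Lemma II.2 and (17) give
$$S^N_{f,f}([0,L])\le CL\|f\|_\infty^2,\qquad S^N_{f,f}((L,\infty))\le\|\nabla f\|_\infty^2/L.$$
For $f=\cos(q\cdot x)$ and $f=\sin(q\cdot x)$, the choice $L=1+|q|$ bounds the total mass by $C(1+|q|)$. By (6), $\sum_kS^N_{kk}$ is the $\nu$-integral of the sum of these two measures. Hence its mass is bounded, and
$$\sum_kS^N_{kk}((L,\infty))\le C\int\min\big(1+|q|,\,|q|^2/L\big)\,\nu(dq)\to0\qquad(L\to\infty),\tag{29}$$
uniformly in $N$.

For real $\theta\in C_c^\infty((0,\infty))$, Proposition II.4 gives
$$\int\theta\,dS_{kl}^N=M^{-1}\operatorname{Tr}\Pi[(f_k^\theta)^*,f_l]\to\langle v_k,\theta(A)v_l\rangle.$$
Every subsequence thus has a further subsequence along which, for all $k,l$ and all bounded continuous $\theta$,
$$\int\theta\,dS^N_{kl}\to\theta(0)Z_{kl}+\langle v_k,\theta(A)v_l\rangle.\tag{30}$$
Here $Z$ is a real positive semidefinite matrix of finite trace. It records the fluctuations within a nearly degenerate Fermi level, and it may depend on the subsequence. We work along such a subsequence for the rest of this section.

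On $\ell^2\oplus L^2(\Sigma)$ put $\tilde A=0\oplus A_+$ and $\tilde v_k=Z^{1/2}\delta_k\oplus v_k$, where $\delta_k$ is the standard basis of $\ell^2$. Let $\mathsf c^*$ and $\mathsf c$ be the creation and annihilation operators on the bosonic Fock space over this space, with vacuum $|0\rangle$. Define
$$\phi_k^\theta=\mathsf c^*\big(\theta(\tilde A)\tilde v_k\big)+\mathsf c\big(\bar\theta(-\tilde A)\tilde v_k\big),\qquad\phi_k=\mathsf c^*(\tilde v_k)+\mathsf c(\tilde v_k).$$

**Lemma IV.1.** *The expectation in $\Omega$ of any product of operators $\Phi(f_k^\theta)$ converges to the vacuum expectation of the corresponding product of the $\phi_k^\theta$.*

*Proof.* For two factors this follows from (28) and (30). It remains to prove Wick's rule in the limit. We write each field, up to a negligible error, as $\Phi_++\Phi_-$. Here $\Phi_-\Omega=\Phi_+^*\Omega=0$, and the commutator of a minus part with a plus part is asymptotically a number. Moving the minus parts to the right then gives the rule.

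Let $d\ge2$. Put $\mathcal N=\sum_{i>N}n_i=\sum_{i\le N}(1-n_i)$, and
$$\Phi_+(B)=\Phi(\Pi^\perp B\Pi),\qquad\Phi_-(B)=\Phi(\Pi B\Pi^\perp).$$
The Cauchy–Schwarz inequality gives
$$\|\Phi_-(B)\psi\|\le M^{-1/2}\sum_{j>N}\|\Pi Bu_j\|\,\|\mathsf a_j\psi\|\le M^{-1/2}\|\Pi B\Pi^\perp\|_2\,\|\mathcal N^{1/2}\psi\|.\tag{31}$$
By duality, the analogous bound holds for $\Phi_+$, with $\mathcal N+1$ in place of $\mathcal N$. For $B\in\mathcal B$ the prefactors are bounded, by Lemma II.2.

The vectors that occur in a product of $r$ fields have $\mathcal N\le r$. On such vectors,
$$\Phi(B)=\Phi_+(B)+\Phi_-(B)+O(M^{-1/2}),$$
$$[\Phi_-(B),\Phi_+(B')]=M^{-1}\operatorname{Tr}\Pi B\Pi^\perp B'+O(M^{-1}).$$
Indeed, the errors are sums of bounded one-particle operators over at most $r$ particles and $r$ holes. As $M\to\infty$, this is the required decomposition.

Let $d=1$, so that $M=1$. By (A3), $\Sigma$ is a single periodic orbit. Thus $A$ has spectrum $\omega_0\mathbb Z$ for some $\omega_0>0$, and its kernel consists of the constants. If $\operatorname{supp}\theta\subset(-\omega_0,\omega_0)$, the symbol of $f^\theta$ equals a constant $\kappa$ on $\Sigma$. Since $\Phi(f^\theta)=\Phi(f^\theta-\kappa)$, (20) and Lemma II.1(ii) give $\Phi(f^\theta)\simeq0$.

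So, up to $\simeq$, every field is the sum of a part $\Phi_+$ with positive frequencies and a part $\Phi_-$ with negative frequencies. Lemmas III.1 and III.2 provide the required commutators and bounds. ∎

**Lemma IV.2.** *Let $q$ be a noncommutative polynomial. Let $\psi_N=q(\Phi(f_k^\theta),\dots)\Omega$ and $\psi_\infty=q(\phi_k^\theta,\dots)|0\rangle$. Then $\|\psi_N\|\to\|\psi_\infty\|$, and*
$$\langle\psi_N,\mathbb H\psi_N\rangle\to\mathsf H[\psi_\infty]:=\langle\psi_\infty,d\Gamma(\tilde A)\psi_\infty\rangle+\frac12\sum_k\|\phi_k\psi_\infty\|^2.$$

*Proof.* Taking the commutator with $\mathbb K$, or with $d\Gamma(\tilde A)$, replaces $\theta(\omega)$ by $\omega\theta(\omega)$ in the corresponding field. Since $\mathbb K\Omega=0$, Lemma IV.1 gives the convergence of the norms and of $\langle\psi_N,\mathbb K\psi_N\rangle$.

The vectors $\psi_N$ lie in the range of a fixed $\mathbb P_E$. Let $F\ge E+1$ and $\theta_F=\vartheta(\cdot/3F)$. Then
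$$\mathbb P_{3F}\big(\Phi_k-\Phi(f_k^{\theta_F})\big)\mathbb P_E=0,$$
and Lemma III.3 gives
$$\|(1-\mathbb P_{3F})\Phi_k\mathbb P_E\|\le\|[\Phi_k,\vartheta_F]\|\le CF^{-1/2}.$$
A bound $CF^{-1/2}$ also holds for $\Phi(f_k^{\theta_F})=\int\hat\theta_F(t)e^{it\mathbb K}\Phi_ke^{-it\mathbb K}dt$ in place of $\Phi_k$. Letting $N\to\infty$ and then $F\to\infty$, we get $\|\Phi_k\psi_N\|\to\|\phi_k\psi_\infty\|$ for each $k$.

It remains to control the sum over large $k$. The number $\mathcal N$ is bounded on $\psi_N$, and all particles and holes of $\psi_N$ lie in the range of $\mathbf 1_E$. We use (31) for the two off-diagonal blocks of $f_k$, and the same Cauchy–Schwarz argument for the two diagonal blocks. For $L\ge E$ this gives
$$\|\Phi_k\psi_N\|^2\le\frac CM\big(\|\Pi^\perp f_k\Pi\|_2^2+\|f_k\mathbf 1_E\|_2^2\big)\le CS_{kk}^N((L,\infty))+\frac{2C}M\|f_k\mathbf 1_L\|_2^2,$$
with $C$ independent of $k$ and $L$. Sum over $k>m$. The first terms are small for large $L$, by (29). By Lemma II.2, the second terms add up to at most $C_L\|\tau_m\mathbf 1_L\|$, which is then small for large $m$, by (18). ∎

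### B. Proof of Theorem I.2

By (13) and Lemma II.3, we must show that $\inf\operatorname{spec}\mathbb H\to E_{\rm RPA}$.

*Lower bound.* The expectation $\langle\Omega,\mathbb H\Omega\rangle=\frac12\sum_kS^N_{kk}([0,\infty))$ is bounded. Proposition III.6 therefore applies to the ground states of $\mathbb H$. Letting $N$, $E$ and $m$ tend to infinity in this order, and using Lemma III.5, we obtain
$$\liminf_{N\to\infty}\ \inf\operatorname{spec}\mathbb H\ge E_{\rm RPA}.$$

*Upper bound.* Take a subsequence that realizes the upper limit and satisfies (30). By induction on the degree, the vectors $\psi_\infty$ of Lemma IV.2 form the algebraic Fock space over
$$\mathfrak h_0=\operatorname{span}\{\theta(\tilde A)\tilde v_k:\theta\in C_c^\infty,\ k\ge1\}.$$
It suffices to show that the infimum of $\mathsf H$ over its unit vectors is at most $E_{\rm RPA}$.

Take the vectors $0\oplus e_\alpha$ from Section III.B, which lie in $\mathfrak h_0$. Add the vectors $e\oplus0$, where $e$ runs over real orthonormal eigenvectors for the $m$ largest nonzero eigenvalues of $Z$, or for all of them if there are fewer. Shrinking the support of $\theta$ to zero shows that the added vectors are limits of elements of $\mathfrak h_0$ in the graph norm of $\tilde A$.

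Let $\pi_m$ be the projection onto the span of all these modes. By (22) and $\operatorname{Tr}Z<\infty$,
$$\epsilon_m:=\sum_k\|(1-\pi_m)\tilde v_k\|^2\to0.$$
Since $\sum_k\|\tilde v_k\|^2<\infty$, the form $\sum_k\phi_k^2$ is bounded by a multiple of the number of bosons plus one. By approximation, we may therefore use any Schwartz wave function of the chosen modes as a trial state.

Assign the frequency $\omega_\alpha^+=\omega_\alpha+1/m$ to the mode $0\oplus e_\alpha$, and $\omega_\alpha^+=1/m$ to the added modes. Let $\mathsf c_\alpha$ be the corresponding annihilation operators. On the trial states,
$$\mathsf H\le\sum_\alpha\omega_\alpha^+\mathsf c_\alpha^*\mathsf c_\alpha+\frac12\sum_k\big(\mathsf c^*(\pi_m\tilde v_k)+\mathsf c(\pi_m\tilde v_k)\big)^2+\frac{\epsilon_m}2.$$
The right side is a finite system of coupled oscillators. Its ground state is Gaussian, and by the computation (25) its energy is
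$$\frac1{2\pi}\int_0^\infty\log\det\big(1+\chi_y^++r_y(1/m)Z_m\big)\,dy+\frac{\epsilon_m}2.$$
Here $0\le Z_m\le Z$ is the spectral truncation of $Z$, and $\chi_y^+$ is the variant of $\chi_y^{(m)}$ from the second part of Lemma III.5.

For positive trace class operators, $\det(1+X+Y)\le\det(1+X)\det(1+Y)$. The contribution of $\chi_y^+$ tends to $E_{\rm RPA}$ by Lemma III.5. If $z_j$ are the eigenvalues of $Z$, the other contribution is at most
$$\frac12\sum_j\Big(\sqrt{m^{-2}+2z_j/m}-m^{-1}\Big).$$
Each summand is at most $z_j$ and tends to zero as $m\to\infty$, so the sum tends to zero. This proves the upper bound. ∎

## V. Global statistics

### A. A preliminary lemma

**Lemma V.1.** *Let $Y$ be a fixed linear combination of the $c_\alpha$, the $c_\alpha^*$ and $\Phi_1,\dots,\Phi_m$. Let $\kappa$ be the limit of $[Y,\Phi_1]$ given by (23). Then, for unit vectors $\psi$ in the range of a fixed $\mathbb P_E$,*
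$$\big\langle\psi,\big([Y,e^{it\Phi_1}]-it\kappa\,e^{it\Phi_1}\big)\psi\big\rangle\to0,$$
*uniformly for bounded $t$.*

*Proof.* The $\Phi_k$ are multiplication operators and commute with $\Phi_1$. So we may take $Y=c_\alpha$ or $Y=c_\alpha^*$.

Put $Y_F=\vartheta_FY\vartheta_F$. For large $F$, the operators $Y_F$ and $Y_F^*$ agree with $Y$ and $Y^*$ on the range of $\mathbb P_F$. We may thus replace $Y$ by $Y_F$ in the claim, and we have
$$\mathbb P_F\big([Y_F,\Phi_1]-\kappa\big)\mathbb P_F=o(1).$$
Moreover,
$$[Y_F,\Phi_1]=\vartheta_F[Y,\Phi_1]\vartheta_F+[\vartheta_F,\Phi_1]Y\vartheta_F+\vartheta_FY[\vartheta_F,\Phi_1].$$
By (23) and Lemmas III.2 and III.3, the upper limit of the norm of this operator is bounded independently of $F$.

Now use Duhamel's formula
$$[Y_F,e^{it\Phi_1}]=i\int_0^te^{i(t-s)\Phi_1}[Y_F,\Phi_1]e^{is\Phi_1}\,ds.$$
By Lemma III.3, for bounded $s$ the vectors $e^{is\Phi_1}\psi$ are within distance $CF^{-1/2}$ of the range of $\mathbb P_F$. The expression in the lemma is therefore $O(F^{-1/2})+o(1)$. Let $N\to\infty$ and then $F\to\infty$. ∎

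### B. Proof of Theorem I.1

Let $\Psi_N$ have energy at most $E_N+\varepsilon\hbar+o(\hbar)$. By Theorem I.2,
$$\limsup_{N\to\infty}\langle\Psi_N,\mathbb H\Psi_N\rangle\le E_{\rm RPA}+\varepsilon.$$
The Cauchy–Schwarz inequality gives
$$\mathbb E\,\mathcal X_N(f)^2\le\|f\|_w^2\sum_k\mathbb E\,\mathcal X_N(f_k)^2\le C\|f\|_w^2,$$
and (8) gives $\sigma^2(f)\le C\|f\|_w^2$. By density and homogeneity, it suffices to treat $f\in C_b^\infty$ with $\|f\|_w=1$. We choose the basis so that $f_1=f$. Then $\mathcal X_N(f)-\Phi_1$ is a constant that tends to zero.

Fix $m$ and a large $E$, and let $\psi$ be as in Proposition III.6. That proposition gives
$$\limsup_{N\to\infty}\Big[\mathcal D(\psi)+\big(\|\Phi_1\Psi_N\|^2-\|\Phi_1\psi\|^2\big)_+\Big]\le2\varepsilon',\qquad\varepsilon'=\varepsilon+E_{\rm RPA}-\mathcal E_m+C_mE^{-1/2}.\tag{32}$$

Let $\mathbf g$ be the first column of $G$. Since $\tilde Q=\frac12\Theta^{-1}(D+D^*)$, the first component of (27) reads
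$$\Phi_1=Y+Y^*+Y_0,\qquad Y=\tfrac12(\Theta^{-1}\mathbf g)\cdot D,\qquad Y_0=\big((1+\chi_0^{(m)})^{-1/2}W\big)_1,$$
with $Y_0$ self-adjoint. By (24), $|\Theta^{-1}\mathbf g|\le1$. Therefore
$$2\|Y\psi\|+\|Y_0\psi\|\le\|D\psi\|+\|W\psi\|\le\sqrt{2\mathcal D(\psi)}\le2\sqrt{\varepsilon'}+o(1).\tag{33}$$
The operators $\tilde Q_\alpha$ are linear combinations of the $Q_\beta$ and the $\Phi_k$. So by (26), the limit of $[Y,\Phi_1]$ is
$$\kappa=\tfrac12\,\mathbf g\cdot\Theta^{-1}\mathbf g=\sigma_m^2.$$

Consider the characteristic function $\Upsilon(t)=\langle\psi,e^{it\Phi_1}\psi\rangle$. We have
$$-i\Upsilon'(t)=\langle\psi,[Y,e^{it\Phi_1}]\psi\rangle+\langle\psi,e^{it\Phi_1}Y\psi\rangle+\langle(Y+Y_0)\psi,e^{it\Phi_1}\psi\rangle.$$
Lemma V.1 and (33) give, uniformly for bounded $t$,
$$|\Upsilon'(t)+t\sigma_m^2\Upsilon(t)|\le2\sqrt{\varepsilon'}+o(1).$$
Since $\Upsilon(0)=1$, integration yields
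$$\big|\Upsilon(t)-e^{-t^2\sigma_m^2/2}\big|\le2|t|\sqrt{\varepsilon'}+o(1).$$
Replacing $\psi$ by $\Psi_N$ changes $\Upsilon$ by at most $CE^{-1/2}$. Let $N\to\infty$, then $E\to\infty$, and then $m\to\infty$. By Lemma III.5, $\varepsilon'\to\varepsilon$ and $\sigma_m^2\to\sigma^2(f)$. This proves (10), and for $\varepsilon=0$ it proves the convergence in distribution.

It remains to treat the moments when $\varepsilon=0$. The same decomposition of $\Phi_1$ gives
$$\|\Phi_1\psi\|^2\le\sigma_m^2+2\sqrt{\varepsilon'}\,\|\Phi_1\psi\|+o(1).$$
Together with (32), and with the limits taken in the same order, this shows
$$\limsup_{N\to\infty}\|\Phi_1\Psi_N\|^2\le\sigma^2(f).$$
The reverse inequality follows from the convergence in distribution and Fatou's lemma. Since the second moments are bounded, the means converge to zero. ∎
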